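\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks,linktocpage]{hyperref}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\fm}{\mathfrak m}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SL}{SL}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
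\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Variation of rationality in smooth proper families of threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that rationality is not a deformation invariant of smooth proper complex threefolds, when threefolds and their families are allowed to be algebraic spaces. Namely, a general cubic threefold has a smooth proper birational model which degenerates smoothly to a rational threefold. We also show that ruledness is not a deformation invariant in this setting, and we determine which conic bundles with smooth discriminant over a rational surface can be connected to $\bP^3$ by birational maps and smooth deformations. Our families are not projective, and the projective case remains open.
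\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about the behaviour of rationality in families of complex threefolds. By a \emph{smooth family of threefolds} we mean a smooth proper morphism
\[
\cX \to B
\]
with connected $3$-dimensional fibers, where $B$ is a smooth variety and $\cX$ is an algebraic space. The fibers $X_b$ are compact Moishezon manifolds, and they are all diffeomorphic. Each of them is birational to a projective variety. We ask whether the rationality of one fiber implies the rationality of the others.

\subsection{Degenerations of cubic threefolds}

Smooth cubic threefolds are irrational by the theorem of Clemens and Griffiths \cite{CG}. Hence the following result gives a negative answer.

\begin{theorem}[= Theorem \ref{thm:cubic}]\label{thm:cubic-intro}
Let $W \subset \bP^4$ be a general cubic threefold. There is a smooth family of threefolds $\cX \to B$ over a pointed curve $(B,0)$ such that $X_0$ is rational, every other fiber is birational to a smooth cubic threefold, and one of these fibers is birational to $W$.
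\end{theorem}

Since a very general cubic threefold is not stably rational \cite{EGS}, a smooth family of threefolds can also have both rational fibers and fibers which are not stably rational.

Here is how this compares with earlier work. Rationality is deformation invariant for curves and surfaces. In smooth projective families it passes from the general fiber to the special one, by de Fernex--Fusi \cite{dFF} in dimension three and by Kontsevich--Tschinkel \cite{KT} in any dimension. Hassett, Pirutka and Tschinkel \cite{HPT} proved that it is not deformation invariant in dimension at least four. The closest result in dimension three is due to Hassett, Kresch and Tschinkel \cite{HKT}, who showed that \emph{stable} rationality varies in smooth projective families. Their stably rational fiber is irrational.

On the analytic side, Campana \cite{Campana} and LeBrun--Poon \cite{LP} found rational twistor spaces with small deformations which are not Moishezon. Such deformations are not bimeromorphic to any algebraic variety, whereas the whole family in Theorem \ref{thm:cubic-intro} is algebraic. Deformations of the small resolutions of conic bundles which appear in twistor theory are studied in \cite{KS}.

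It has been known since the work of Collino \cite{Collino} that intermediate Jacobians of cubic threefolds can converge to the Jacobian of a curve. In his degeneration the limiting cubic is singular along a curve. Theorem \ref{thm:cubic-intro} shows that the Clemens--Griffiths obstruction can disappear while the threefolds stay smooth.

\subsection{Immersed discriminants and applications}

Let $C$ be a smooth projective curve, let $\eta \in H^1(C,\Z/2)$ be nonzero, and let $\nu\colon C \to \bP^2$ be birational onto its image. These data determine a conic bundle threefold $Y(C,\eta,\nu)$ up to birational equivalence, see \S\ref{ss:data}. To obtain a smooth projective model one usually resolves the singularities of $\nu(C)$. This step does not work in families in which the singularities collide, as when three nodes merge into a triple point. We keep the singularities and take small resolutions of the total space. For this we only need the branches of $\nu(C)$ to be smooth.

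\begin{theorem}[see Theorem \ref{thm:families}]\label{thm:families-intro}
Let $(C_b,\eta_b,\nu_b)$ be a family of such data over a smooth variety $B$, in which every $\nu_b$ is an immersion. Then \'etale locally on $B$ there is a smooth family of threefolds whose fiber over $b$ is birational to $Y(C_b,\eta_b,\nu_b)$.
\end{theorem}

The strategy of deforming a conic bundle along a prescribed deformation of its discriminant comes from \cite[\S 5]{HKT}. The idea of killing the obstructions by elementary transformations is due to de Jong \cite{deJong}. The main additional ingredient is Proposition \ref{prop:model}, which provides a model with no double lines, even over the singular points of $\nu(C)$.

To prove Theorem \ref{thm:cubic-intro} we use the degeneration of plane quintics to hyperelliptic curves \cite{Griffin, Hacking}. We show that after a suitable family of Cremona transformations it becomes a family of immersed curves of degree $25$. Applying Theorem \ref{thm:families-intro} to all immersions of a large degree gives two more results.

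\begin{corollary}[see Corollary \ref{cor:ruled}]
There is a smooth family of threefolds which has a rational fiber and whose general fiber is not ruled.
\end{corollary}

We say that two smooth proper threefolds are \emph{birationally deformation equivalent} if one can pass from one to the other in finitely many steps, each of which is a birational map or the passage between two fibers of a smooth family.

\begin{corollary}[= Corollary \ref{cor:AM}]\label{cor:AM-intro}
A standard conic bundle over a rational surface with nonempty smooth discriminant is birationally deformation equivalent to $\bP^3$ if and only if its discriminant is connected. In particular, every smooth cubic threefold is birationally deformation equivalent to $\bP^3$.
\end{corollary}

Thus for these conic bundles the only obstruction is the torsion in $H^3(-,\Z)$, introduced by Artin and Mumford \cite{AM}.

\subsection{The projective case}

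The deformation invariance of rationality in dimension three is most often asked for smooth \emph{projective} families, as in \cite{HKT}. We do not settle this form of the problem. Our small resolutions are not projective (Remark \ref{rem:nonprojective}), and Corollary \ref{cor:AM-intro} says nothing about obstructions which require a polarization, such as those of \cite{KKPY}. What our results show is that a proof of deformation invariance would have to use more than smoothness and properness. We do not know the answer to the following intermediate question.

\begin{question}
Is there a smooth family of threefolds over a curve with one rational fiber, all of whose other fibers are projective and irrational?
\end{question}

\subsection*{Notation and conventions}

The ground field is $\C$. Varieties are irreducible, and \'etale neighborhoods are connected. An \emph{immersion} of a smooth curve is a morphism with nowhere vanishing differential. A \emph{standard conic bundle} is a conic bundle of relative Picard rank one between smooth projective varieties. We write $\bP(E)$ for the bundle of lines in $E$.

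\section{Conic bundles with singular discriminant}

This section deals with a single conic bundle. In \S\ref{ss:data} we recall how its birational type is encoded by ramification, and we give the rationality criterion which will be applied to special fibers. In \S\ref{ss:simple} we construct the models that we are going to deform.

\subsection{Ramification data}\label{ss:data}

Let $S$ be a smooth projective rational surface and let $K = \C(S)$. A \emph{ramification datum} on $S$ is a triple $(C,\eta,\nu)$, where $C$ is a smooth projective connected curve, $\eta \in H^1(C,\Z/2)$ is nonzero, and $\nu\colon C \to S$ is birational onto its image $D$.

We use the beginning of the Artin--Mumford exact sequence \cite[Theorem 1]{AM}:
\[
0 \to \Br(K) \to \bigoplus_{\text{curves } \Gamma \subset S} H^1(\C(\Gamma),\Q/\Z) \to \bigoplus_{p \in S} \Q/\Z .
\]
The last map adds up the ramification of a cover along the branches through $p$, so it kills $\eta$. Hence there is a unique $\alpha \in \Br(K)$ whose residue is $\eta$ along $D$ and zero along every other curve. It has order $2$. As period and index agree over $K$ \cite{deJong}, it is the class of a conic over $K$, unique up to isomorphism. We write $Y(C,\eta,\nu)$ for any complex threefold with the same function field as this conic.

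Let $S' \to S$ be a birational morphism of smooth projective surfaces, and let $\nu'$ be the lift of $\nu$. The class defined by $(C,\eta,\nu')$ has the required residues on $S$, so it equals $\alpha$. Since $C$ has positive genus, no birational map contracts $D$. It follows that
\begin{equation}\label{eq:cremona}
Y(C,\eta,\psi \circ \nu) \text{ is birational to } Y(C,\eta,\nu)
\end{equation}
for every birational map $\psi$ from $S$ to a smooth projective surface.

\begin{lemma}\label{lem:hyperelliptic}
Let $f \in \C[y]$ be squarefree of odd degree at least $3$, and let $\nu\colon C \to \bP^2$ be the normalization of the closure of the curve $z^2 = f(y)$. Then $Y(C,\eta,\nu)$ is rational for every $\eta \neq 0$.
\end{lemma}

\begin{proof}
The $2$-torsion of $\Pic(C)$ is generated by differences of Weierstrass points. So $\eta$ is the class of $\C(C)(\sqrt{f_1})$ for some factorization $f = f_1f_2$. Consider the conic
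\[
w^2 = f_1(y)u^2 + 2z\,uv + f_2(y)v^2
\]
over $\C(y,z)$. On $\A^2$ its class is ramified only along $z^2 = f(y)$, with residue $\eta$. By purity and $\Br(\A^2) = 0$, this class is $\alpha$. Setting $v=1$ and solving for $z$, we see that the function field is $\C(y,u,w)$.
\end{proof}

\subsection{Simple forms}\label{ss:simple}

Let $q$ be a quadratic form on a rank $3$ vector bundle $E$, with values in a line bundle $L$. After tensoring $E$ with $L \otimes (\det E)^{-1}$ we have $L = \det E$, and the conic bundle $\{q=0\} \subset \bP(E)$ is unchanged. With this normalization $\det q$ is a section of $\det E$. Its zero scheme is the \emph{discriminant}. We also write $q(-,-)$ for the symmetric bilinear form with $q(v,v)=q(v)$.

\begin{definition}
A \emph{simple form} is a pair $(E,q)$, where $E$ is a rank $3$ vector bundle and $q$ is a quadratic form on $E$ with values in $\det E$ which has rank at least $2$ at every point.
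\end{definition}

Splitting off a nondegenerate summand of rank $2$, we can write a simple form \'etale locally as
\begin{equation}\label{eq:normal-form}
xy - \delta z^2,
\end{equation}
where $\delta$ is an equation of the discriminant. The lines in the singular fibers define an \'etale double cover of the discriminant, which we call the \emph{cover of lines}. On a smooth variety, the residue of the generic conic along a reduced component of the discriminant is the class of this cover.

\begin{proposition}\label{prop:model}
For every ramification datum $(C,\eta,\nu)$ on $S$ there is a simple form on $S$ whose discriminant is the reduced curve $D=\nu(C)$ and whose generic conic has class $\alpha$.
\end{proposition}

\begin{proof}
Let $\Sigma \subset D$ be a nonempty finite set containing the singular points of $D$. By Proposition \ref{prop:symbol} there is an open set $U \supset \Sigma$ such that $\alpha$ is the class of
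\[
q = x^2 - ay^2 - \delta z^2,
\]
where $a$ is invertible on $U$ and $\delta$ is an equation of $D \cap U$.

There are finitely many curves $\Gamma \subset S \setminus U$, and $\alpha$ is unramified along each of them. So there are $\cO_{S,\Gamma}$-lattices $E_\Gamma \subset K^3$ and $L_\Gamma \subset K$ such that $q\colon E_\Gamma \to L_\Gamma$ is nondegenerate. Together with $\cO_U^3$ and $\cO_U$ they define reflexive sheaves $E$ and $L$, which are locally free because $S$ is a smooth surface. The form $q\colon E \to L$ is regular in codimension one, hence everywhere, and its discriminant is $D$.

On $U$ its rank is at least $2$ by construction. At any point the corank is at most the multiplicity of $D$, and this multiplicity is at most $1$ outside $U$. It remains to normalize $L$ as above.
\end{proof}

\section{Constructing smooth families}

The aim of this section is Theorem \ref{thm:families}. The obstructions to deforming a simple form together with its discriminant lie in $H^2(S,E^\vee)$ (Lemma \ref{lem:lifting}), and this group can be killed by blowing up $S$ (Lemma \ref{lem:vanishing}). The resulting family of conic bundles is resolved in Lemma \ref{lem:resolution}.

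\subsection{Deformations of simple forms}

\begin{lemma}\label{lem:lifting}
Let $S$ be a smooth projective surface, $(B,0)$ a smooth pointed variety, and $\cD \subset S \times B$ an effective divisor which is flat over $B$. Let $(E,q)$ be a simple form on $S$ with discriminant $D_0$, and assume that $H^2(S,E^\vee)=0$. Then, after replacing $B$ by an \'etale neighborhood of $0$, the form $(E,q)$ extends to a simple form on $S \times B$ with discriminant $\cD$.
\end{lemma}

\begin{proof}
We deform triples $(E,q,\iota)$, where $\iota\colon \det E \simeq \cO(\cD)$ sends $\det q$ to the canonical section. Locally we trivialize $\cO(\cD)$, so that this section becomes a function $\delta$, and we choose a frame of $E$ compatible with $\iota$. A triple is then a map to the variety $N$ of symmetric $3 \times 3$ matrices of rank at least $2$, with determinant $\delta$. Changes of frame act through $\SL_3$.

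The morphism $\det\colon N \to \A^1$ is smooth, because its differential is the adjugate matrix, which does not vanish on $N$. Its fiber over $c$ is the $\SL_3$-orbit of $\operatorname{diag}(1,1,c)$, also for $c=0$. Therefore the action morphism
\[
\SL_3 \times N \to N \times_{\A^1} N
\]
is smooth: both sides are smooth over $N$, and on the fibers it is an orbit map.

Suppose that the triple has been extended over the $n$-th infinitesimal neighborhood of $0 \in B$, and let $I = \fm_0^{n+1}/\fm_0^{n+2}$. By the two smoothness statements, extensions to the next order exist locally on $S$, and any two of them are locally isomorphic. Their automorphisms form the sheaf $\mathfrak g \otimes I$, where $\mathfrak g \subset \mathfrak{sl}(E)$ is the stabilizer of $q$, a subbundle of rank $8-5=3$. So the obstruction to a global extension lies in $H^2(S,\mathfrak g) \otimes I$.

We claim that $\mathfrak g \simeq E^\vee$. View $q$ as a map $E \to E^\vee \otimes \det E$. View a section $A$ of $E^\vee \simeq \bigwedge^2 E \otimes (\det E)^{-1}$ as a skew map in the opposite direction. Then $Aq$ is traceless and $(Aq)^{t}q + q(Aq) = 0$, so $A \mapsto Aq$ maps $E^\vee$ to $\mathfrak g$. A nonzero skew $3\times 3$ matrix has a one-dimensional kernel, which cannot contain the image of $q$. Hence the map is injective on fibers, and the claim follows.

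All the obstructions therefore vanish. Grothendieck's existence theorem gives a triple over $\wh{\cO}_{B,0}$. Artin approximation \cite{Artin} then gives one over an \'etale neighborhood of $0$ with the same central fiber.
\end{proof}

The next lemma is a version of the elementary transformations of \cite{deJong}. We perform them along exceptional curves, which makes the computation short.

\begin{lemma}\label{lem:vanishing}
Let $(E,q)$ be a simple form on a smooth projective surface $S$ whose discriminant is a curve $D$. There exist a blow up $S' \to S$ of finitely many points outside $D$ and a simple form $(E',q')$ on $S'$ which agrees with $(E,q)$ away from the exceptional curves, is nondegenerate along them, and satisfies $H^2(S',E'^\vee)=0$.
\end{lemma}

\begin{proof}
By Serre duality and induction, it suffices to lower $h^0(E \otimes \omega_S)$ by one blow up whenever this number is positive. Let $s \neq 0$ be a section of $E \otimes \omega_S$ and let $p \in S$ be a general point.

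The isotropic vectors span the fiber of $E$ at $p$, so one of them is not orthogonal to $s(p)$. As the conic over $p$ is smooth, we can extend this vector to the first member of a local frame $e_1,e_2,e_3$ with
\[
q(e_1,e_1),\ q(e_1,e_2) \in \fm_p^4 .
\]
The coefficient of $e_3$ in $s$ is then nonzero at $p$.

Let $\sigma\colon S' \to S$ be the blow up of $p$, with exceptional curve $F$. Let $E'$ be equal to $\sigma^*E$ away from $F$, and to
\[
\cO(2F)e_1 \oplus \cO e_2 \oplus \cO(-2F)e_3
\]
near $F$. By the choice of frame, $q$ defines a regular form $q'$ on $E'$. We have $\det E' = \sigma^*\det E$ and $\det q' = \sigma^*\det q$, so $q'$ is nondegenerate along $F$.

Restricting to $S \setminus \{p\}$ and extending over $p$ gives an injection
\[
H^0(S',E' \otimes \omega_{S'}) \to H^0(S,E \otimes \omega_S).
\]
Since $\omega_{S'}(-2F) = (\sigma^*\omega_S)(-F)$, the coefficient of $e_3$ in any element of the image vanishes at $p$. Thus $s$ is not in the image.
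\end{proof}

\subsection{Simultaneous small resolutions}

\begin{definition}
A \emph{family of immersed curves} in a smooth projective surface $S$ is a smooth projective family $\cC \to B$ of connected curves over a smooth variety, with a morphism $\nu\colon \cC \to S$ such that every $\nu_b\colon C_b \to S$ is an immersion and is birational onto its image.
\end{definition}

Given such a family, let $\cD \subset S \times B$ be the reduced image of $\cC$. The morphism $\cC \to S \times B$ is finite and unramified, so \'etale locally on the target it is a disjoint union of closed embeddings \cite[Tag 04HJ]{Stacks}. Therefore $\cD$ has \'etale local equations
\begin{equation}\label{eq:branches}
\delta = h_1 \cdots h_m,
\end{equation}
where every divisor $\{h_i=0\}$ is smooth over $B$. Since $\nu_b$ is birational onto its image, two of these divisors have no common component in any fiber. In particular $\cD$ is flat over $B$, with reduced fibers $D_b = \nu_b(C_b)$.

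\begin{lemma}\label{lem:resolution}
Let $\cV \to S \times B$ be the conic bundle of a simple form with discriminant $\cD$, and let $0 \in B$. After replacing $B$ by an \'etale neighborhood of $0$, there exist a smooth family of threefolds $\cX \to B$ and a $B$-morphism $\cX \to \cV$ such that every $X_b \to V_b$ is a small resolution.
\end{lemma}

\begin{proof}
Let $Z \subset \cV$ be the locus where $\cV \to B$ is not smooth. By \eqref{eq:normal-form} and \eqref{eq:branches}, \'etale locally near a point of $Z$ the variety $\cV$ is given by
\begin{equation}\label{eq:local-model}
xy = h_1 \cdots h_m,
\end{equation}
and $Z$ is the set where $x$, $y$ and at least two of the $h_i$ vanish. So $Z$ is finite over $B$.

We first resolve \eqref{eq:local-model} by the standard construction, see \cite{Katz}. On the variety $xy = u_1 \cdots u_m$, take the closure of the graph of the rational maps
\[
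(x : u_1 \cdots u_i) = (u_{i+1} \cdots u_m : y), \qquad 1 \le i \le m-1 .
\]
This is a proper modification with fibers of dimension at most one. It is an isomorphism except where $x$, $y$ and two of the $u_i$ vanish. It is covered by $m$ charts
\[
\{ab = u_i\} \subset \A^2_{a,b} \times \A^m_u, \qquad x = a\,u_1 \cdots u_{i-1}, \quad y = b\,u_{i+1} \cdots u_m .
\]
Pulling back along $u_i = h_i$, we get a proper modification of \eqref{eq:local-model} which is an isomorphism outside $Z$. Its charts $ab = h_i$ are smooth over $B$ of relative dimension $3$, because $\{h_i=0\}$ is smooth over $B$.

Now we glue. Let $z_1,\dots,z_k$ be the points of $Z$ over $0$, and choose \'etale neighborhoods $U_j \to \cV$ of $z_j$ on which this modification is defined. Over the henselization of $B$ at $0$, the finite scheme $Z$ is a disjoint union of strictly henselian local schemes $Z_j \ni z_j$, and $U_j \to \cV$ has a section over $Z_j$. The decomposition and the sections are defined over an \'etale neighborhood of $0$. Each section is open and closed in $U_j \times_\cV Z$, and we remove the rest of $U_j \times_\cV Z$ from $U_j$.

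The \'etale morphism $U = \bigsqcup U_j \to \cV$ is now an isomorphism over $Z$. Hence the complement of the diagonal in $U \times_\cV U$ lies over $\cV \setminus Z$. It follows that the modification of $U$ and the identity of $\cV \setminus Z$ form a descent datum for the \'etale cover $U \sqcup (\cV \setminus Z) \to \cV$. \'Etale descent is effective for algebraic spaces, and we obtain $\cX \to \cV$.

This morphism is proper and $\cX$ is smooth over $B$, as both properties can be checked \'etale locally on $\cV$. Each $X_b$ has pure dimension $3$, and $X_b \to V_b$ is an isomorphism outside finitely many curves. So $X_b$ is a connected small resolution of $V_b$.
\end{proof}

\begin{theorem}\label{thm:families}
Let $(\cC \to B,\nu)$ be a family of immersed curves in a smooth projective rational surface $S$. Let $(\eta_b)$ be a nonzero section of the local system $H^1(C_b,\Z/2)$, and let $0 \in B$. After replacing $B$ by an \'etale neighborhood of $0$, there is a smooth family of threefolds $\cX \to B$ such that $X_b$ is birational to $Y(C_b,\eta_b,\nu_b)$ for every $b \in B$.
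\end{theorem}

\begin{proof}
Take the simple form given by Proposition \ref{prop:model} for $(C_0,\eta_0,\nu_0)$, and modify it by Lemma \ref{lem:vanishing} to a form on $S'$. After shrinking $B$, no curve $D_b$ passes through a point that we have blown up. So we have a family of immersed curves in $S'$. By Lemma \ref{lem:lifting}, over an \'etale neighborhood of $0$ the form extends to a simple form on $S' \times B$ with discriminant $\cD$. Let $\cV$ be its conic bundle and let $\cX \to \cV$ be given by Lemma \ref{lem:resolution}.

The cover of lines pulls back to an \'etale double cover of $\cC$, whose class on $C_0$ is $\eta_0$. As $B$ is connected, its class on $C_b$ is $\eta_b$ for every $b$. Thus the generic conic of $V_b \to S'$ has residue $\eta_b$ along $D_b$ and is unramified elsewhere. By \S\ref{ss:data}, both $V_b$ and $X_b$ are birational to $Y(C_b,\eta_b,\nu_b)$.
\end{proof}

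\begin{remark}\label{rem:nonprojective}
Since $\eta_b \neq 0$, every prime divisor on $V_b$ which does not dominate $S'$ is the preimage of a curve. The generic conic has Picard rank one, so $V_b$ is $\Q$-factorial. If $D_b$ is singular, then $X_b \to V_b$ is a nontrivial small morphism, and therefore $X_b$ is not projective.
\end{remark}

\section{Cubic threefolds and applications}

We now apply Theorem \ref{thm:families} to families in which one member is a hyperelliptic curve as in Lemma \ref{lem:hyperelliptic}. For Theorem \ref{thm:cubic} the other members are Cremona transforms of plane quintics, and the family is built in Proposition \ref{prop:quintics}. For Corollaries \ref{cor:ruled} and \ref{cor:AM} they are arbitrary immersed curves of large degree.

\subsection{Cubic threefolds}

\begin{theorem}\label{thm:cubic}
Let $W \subset \bP^4$ be a general cubic threefold. There is a smooth family of threefolds $\cX \to B$ over a pointed curve $(B,0)$ such that $X_0$ is rational, every other fiber is birational to a smooth cubic threefold, and one of these fibers is birational to $W$.
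\end{theorem}

We need the classical correspondence between cubic threefolds and plane quintics. Let $\cR$ be the space of pairs $(C,\eta)$, where $C \subset \bP^2$ is a smooth quintic and $\eta$ is a nontrivial $2$-torsion line bundle such that $h^0(\cO_C(1) \otimes \eta)$ is odd. The parity of a theta characteristic is constant in families \cite{Mumford}, so $\cR$ is a finite \'etale cover of the space of smooth quintics.

Fix a line in $\bP^4$. Let $\cU$ be the space of smooth cubics containing it for which the projection from the line has smooth discriminant. This is an open subset of a projective space. Every smooth cubic threefold is isomorphic to a member of $\cU$, and the discriminant with its cover of lines defines a surjective morphism
\begin{equation}\label{eq:U-R}
\cU \to \cR,
\end{equation}
see \cite{Beauville} and \cite[Introduction and \S4]{CF}. A cubic lying over $(C,\eta)$ is birational to $Y(C,\eta,C \subset \bP^2)$.

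Griffin \cite{Griffin} found that smooth plane quintics specialize to hyperelliptic curves. This degeneration takes place on a singular limit of the plane \cite{Hacking, DS}. The next proposition moves it to a fixed plane, using a limit of the net of quintics with six double points.

\begin{proposition}\label{prop:quintics}
There exist a smooth morphism $(B,0) \to (T,0)$ onto a smooth pointed curve and a family of immersed curves $(\cC \to B,\nu)$ in $\bP^2$ with the following properties.
\begin{enumerate}
\item Up to a Cremona transformation, $\nu_0$ is the normalization of a curve $z^2 = f(y)$, where $f$ is squarefree of degree $13$.
\item For $t \neq 0$ the fiber $B_t$ is an open subset of the space of smooth plane quintics. For $b \in B_t$, the map $\nu_b$ is the inclusion of the corresponding quintic followed by a Cremona transformation.
\end{enumerate}
\end{proposition}

\begin{proof}
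Consider the surface
\[
P_0 = \{xw = z^2 - y^{13}\} \subset \bP(1,2,13,25)_{x,y,z,w}.
\]
Its only singular point is $(0:0:0:1)$, of type $\frac1{25}(2,13) = \frac1{25}(1,4)$, which is a $T$-singularity. The class $-K_{P_0} = \cO(15)$ is ample and has square $9$. By \cite[\S3]{HP}, a projective surface with $T$-singularities and ample anticanonical class has a $\Q$-Gorenstein smoothing. So $P_0$ is the central fiber of a flat projective family $\cP \to T$ whose other fibers are smooth del Pezzo surfaces of degree $9$, that is, planes. In what follows we replace $T$ by \'etale neighborhoods of $0$ when needed.

The sheaf $\cO(25)$ on $P_0$ is an ample line bundle with square $25$ and no higher cohomology. As $H^2(P_0,\cO)=0$, it extends to a line bundle $\cL$ on $\cP$, which is $\cO_{\bP^2}(5)$ on the other fibers. The direct image of $\cL$ on $T$ is a vector bundle of rank $21$ which commutes with base change. In the chart $\{x=1\} \simeq \A^2_{y,z}$ of $P_0$, the sections of $\cO(25)$ are the polynomials
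\begin{equation}\label{eq:sections}
c(z^2-y^{13}) + z\,a(y) + a'(y), \qquad c \in \C, \quad \deg a \le 6, \quad \deg a' \le 12 .
\end{equation}

We next map $\cP$ to the plane. Let $g = \prod_{i=1}^6 (y-y_i)$ have distinct roots, and let $p_i = (y_i,0) \in \A^2$. The polynomial \eqref{eq:sections} is singular at all the $p_i$ if and only if $g$ divides $a$ and $g^2$ divides $a'-cy^{13}$. These sections have the basis
\[
s_0 = g^2, \qquad s_1 = gz, \qquad s_2 = z^2 - yg^2 .
\]
Thus the six double points impose $18$ independent conditions. Extend the $p_i$ to disjoint sections of $\cP \to T$. By independence, $s_0,s_1,s_2$ extend to sections of $\cL$ which vanish doubly along them. Let $\cP' \to \cP$ be the blow up of the six sections, with exceptional divisor $F$. We have obtained three sections of $\cL(-2F)$ on $\cP'$.

They have no common zero on the central fiber. Indeed, in $\A^2$ the common zeros of the $s_j$ are the points $p_i$. At $p_i$ the functions $g,z$ are local coordinates, and the leading forms $g^2$, $gz$, $z^2-y_ig^2$ span all quadratic forms. On $\{x=0\}$ we have $z^2=y^{13}$, $s_1 = y^6z$ and $s_2=w$, so $s_1$ and $s_2$ do not vanish together. After shrinking $T$ we get a morphism
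\[
\Psi\colon \cP' \to \bP^2 .
\]
On each fiber $\cL(-2F)$ has square $25 - 6\cdot 4 = 1$, so each $\Psi_t$ is birational.

Let $f$ be monic and squarefree of degree $13$, and coprime to $g$. The section $z^2-f(y)$ of $\cO(25)$ defines a curve $C_0 \subset P_0$ which avoids the singular point and the $p_i$. Eliminating $w$ identifies it with the smooth curve $z^2 = x^{26}f(y/x^2)$ in $\bP(1,2,13)$. It has one point at infinity, where $y$ and $z$ have poles of orders $2$ and $13$. The restriction of $\Psi_0$ to $C_0$ is an immersion:
\begin{itemize}
\item At a finite point with $g \neq 0$, the functions $y$ and $z$ are polynomials in $s_1/s_0 = z/g$ and $s_2/s_0 = (z/g)^2-y$.
\item At a point with $g=0$ we have $z \neq 0$. So $s_2 \neq 0$ and $s_1/s_2$ has a simple zero.
\item At infinity $s_1 \neq 0$, and $s_0/s_1 = g/z$ has a simple zero.
\end{itemize}

Finally, consider the $\bP^{20}$-bundle over $T$ of curves in the linear systems $|\cL_t|$. Let $B$ be the open subset of smooth curves which avoid the six sections and the singular point of $P_0$, and on which $\Psi$ is an immersion. It contains the point $0=[C_0]$, and we replace $T$ by the image of $B$. Let $\nu$ be the restriction of $\Psi$ to the universal curve. The birational morphism $\Psi_t$ does not contract $C_b$, so $\nu_b$ is birational onto its image. Properties (1) and (2) hold by construction.
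\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cubic}]
Take the family of Proposition \ref{prop:quintics}. Pass to an \'etale neighborhood of $0 \in B$ on which the local system $H^1(C_b,\Z/2)$ is constant. The open set $B^\circ \subset B$ lying over $T \setminus \{0\}$ is connected. So we can choose a section $(\eta_b)$ with $(C_b,\eta_b) \in \cR$ for all $b \in B^\circ$.

After a further \'etale base change, Theorem \ref{thm:families} gives a smooth family $\cX \to B$. By \eqref{eq:cremona} and Lemma \ref{lem:hyperelliptic}, the fiber $X_0$ is rational. By \eqref{eq:cremona} and the surjectivity of \eqref{eq:U-R}, every $X_b$ with $b \in B^\circ$ is birational to a smooth cubic threefold.

Fix $t \neq 0$ with $B_t \neq \emptyset$. Both $B_t$ and $\cR$ are \'etale over the space of quintics, so the image of $B_t \to \cR$ is open. Its preimage under \eqref{eq:U-R} is a dense open subset of $\cU$. Hence a general cubic $W$ is birational to $X_b$ for some $b \in B^\circ$.

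Choose an irreducible curve in $B$ through $0$ and $b$, and pull $\cX$ back to its normalization. Mark a point above $0$, and delete the finitely many other points which do not map to $B^\circ$. This is the required family.
\end{proof}

\subsection{Applications}

Fix $g \ge 2$ and $d \ge 2g+1$. Let $M$ be the fine moduli space of genus $g$ curves with a symplectic level $4$ structure. It is a smooth irreducible variety. Reducing the first basis vector modulo $2$ gives a nonzero class $\eta$ on each curve, and every pair $(C,\eta)$ of genus $g$ occurs in this way.

Let $H_{g,d} \to M$ be the space of immersions $\nu\colon C \to \bP^2$ of degree $d$ which are birational onto their image. It is open in the relative space of morphisms. Line bundles of degree $d$ on $C$ are nonspecial. So $H^1(C,\nu^*T_{\bP^2})=0$, and the fiber over $C$ is open in a projective bundle over $\Pic^d(C)$. Hence $H_{g,d}$ is smooth, and it is irreducible once we know that it is nonempty.

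We also allow $g=1$. In that case we take for $M$ a single point, given by any chosen pair $(C,\eta)$.

\begin{lemma}\label{lem:rational-point}
There is a point $(C,\eta,\nu) \in H_{g,d}$ for which $Y(C,\eta,\nu)$ is rational.
\end{lemma}

\begin{proof}
Take $C$ of the form $z^2=f(y)$ with $\deg f = 2g+1$, and let $A$ be a sum of $d-2$ general points of $C$. The divisor $2\infty+A$ is very ample. Let $h$ be a general function with poles bounded by it, and let $\nu=(1:y:h)$. This map has degree $d$.

At a point of $A$ the function $1/h$ is a local parameter. At the ramification points of $y$ the map $\nu$ is immersive because $h$ is general. At all the other points $y$ is a local coordinate. Finally $h = h_0(y)+h_1(y)z$ for rational functions $h_0$ and $h_1\neq 0$, so $(y,z) \mapsto (y,h)$ is a Cremona transformation. We conclude by \eqref{eq:cremona} and Lemma \ref{lem:hyperelliptic}.
\end{proof}

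\begin{corollary}\label{cor:ruled}
For every $g \ge 2$ there is a smooth family of threefolds with a rational fiber, whose general fiber is not ruled and is birational to a standard conic bundle whose discriminant is a general curve of genus $g$.
\end{corollary}

\begin{proof}
Take $d \ge \max(2g+1,12)$ and apply Theorem \ref{thm:families} to $H_{g,d}$, at the point given by Lemma \ref{lem:rational-point}. At a general point of $H_{g,d}$, the curve $\nu(C)$ is a general projection of an embedded curve, so it is nodal. Let $S \to \bP^2$ be the blow up of its nodes, with exceptional divisor $F$, and let $\ell$ be the pullback of a line. Proposition \ref{prop:model} gives a model $Y \to S$ of $Y(C,\eta,\nu)$ with discriminant $C$. It is standard because $C$ is smooth and $\eta \neq 0$. The divisor
\[
4K_S + C \sim (d-12)\ell + 2F
\]
is effective. By Sarkisov's theorem \cite{Sarkisov}, this implies that every birational map from $Y$ to a conic bundle preserves the fibrations. The generic conic of $Y \to S$ has no rational point, so $Y$ is not ruled.
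\end{proof}

\begin{corollary}\label{cor:AM}
A standard conic bundle over a rational surface with nonempty smooth discriminant is birationally deformation equivalent to $\bP^3$ if and only if its discriminant is connected. In particular, every smooth cubic threefold is birationally deformation equivalent to $\bP^3$.
\end{corollary}

\begin{proof}
Let $Y \to S$ be the conic bundle and let $C$ be its discriminant. If $C$ is disconnected, then $H^3(Y,\Z)$ has nonzero torsion \cite{AM}. This torsion subgroup is constant in smooth families by Ehresmann's theorem. It is also a birational invariant: the proof in \cite{AM} uses only the resolution of indeterminacy by smooth blow ups, and applies to algebraic spaces. So $Y$ is not equivalent to $\bP^3$.

Suppose that $C$ is connected, of genus $g$. Its cover of lines $\eta$ is \'etale and nontrivial, so $g \ge 1$. By Max Noether's theorem there is a birational map $S \dashrightarrow \bP^2$ which takes $C$ to a curve with only ordinary multiple points. A general quadratic transformation preserves this property and doubles the degree. So by \eqref{eq:cremona}, $Y$ is birational to $Y(C,\eta,\nu)$ for a point of $H_{g,d}$ with $d \ge 2g+1$.

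Apply Theorem \ref{thm:families} at this point and at the point of Lemma \ref{lem:rational-point}. Since $H_{g,d}$ is irreducible, the images of the two \'etale neighborhoods meet. Over a common point the two families have birational fibers. This connects $Y$ to a rational threefold.

The last statement follows because the blow up of a smooth cubic threefold along a general line is a standard conic bundle whose discriminant is a smooth plane quintic.
\end{proof}

\appendix
\section{Symbols at singular points of the discriminant}

Here we prove the local statement behind Proposition \ref{prop:model}. After completion at a point of $D$ the class $\alpha$ splits. The work lies in finding a presentation of $\alpha$ which is valid on a Zariski neighborhood.

\begin{proposition}\label{prop:symbol}
Let $(C,\eta,\nu)$ be a ramification datum on $S$, with image $D$ and class $\alpha \in \Br(K)$. Let $R$ be the semilocal ring of $S$ at a nonempty finite set $\Sigma \subset D$. Then $\alpha$ is a quaternion symbol $(a,\delta)$, where $a \in R^\times$ and $\delta \in R$ is an equation of $D$.
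\end{proposition}

\begin{proof}
By Lemma \ref{lem:splitting} below, $\alpha$ is split by $K(\sqrt a)$ for some $a \in R^\times$. The ring $R$ is regular and semilocal, hence factorial. So $\alpha=(a,c)$ with $c \in R$ squarefree. The residue of $(a,c)$ at a prime $\pi$ is the class of $a$ if $\pi$ divides $c$, and is trivial otherwise. Thus an equation of $D$ divides $c$, and $a$ is a square in the residue field of every other prime factor $\pi$ of $c$.

Such a prime splits in $R[\sqrt a]$. This ring is finite \'etale over $R$, and it is a domain because $\alpha \neq 0$, so it is again factorial. Therefore $\pi$ is a unit times a norm from $K(\sqrt a)$. Dividing $c$ by these norms does not change the symbol, and leaves an equation of $D$.
\end{proof}

\begin{lemma}\label{lem:splitting}
There is $a \in R^\times$ such that $K(\sqrt a)$ splits $\alpha$.
\end{lemma}

\begin{proof}
Let $\fm$ be the radical of $R$ and let $\wh R = \prod_{p \in \Sigma} \wh{\cO}_{S,p}$ be the completion. Scaling the form and the variables, we can represent $\alpha$ by
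\[
q = c_1x_1^2 + c_2x_2^2 + c_3x_3^2,
\]
where $c_i \in R$ and $c_1c_2c_3$ is squarefree. This product remains squarefree in each $\wh\cO_{S,p}$.

The cover $\eta$ is \'etale, so it splits over every formal branch of $D$. Hence $\alpha$ has no residues on $\wh\cO_{S,p}$. By purity it comes from $\Br(\wh\cO_{S,p})=0$. So there is $v \in \wh R^3$ with $q(v)=0$ whose coordinates have no common prime factor in any $\wh\cO_{S,p}$.

No prime $\pi$ divides all of $c_1v_1$, $c_2v_2$, $c_3v_3$. Indeed, we may assume that $\pi$ does not divide $c_1c_2$. Then it divides $v_1$ and $v_2$, so $\pi^2$ divides $c_3v_3^2$, and $\pi$ divides $v_3$ as well, a contradiction. Therefore the ideal $q(v,\wh R^3)$ contains $\fm^r$ for some $r \ge 1$. By Nakayama's lemma,
\begin{equation}\label{eq:nakayama}
q(v',R^3) \supset \fm^r \quad \text{for every } v' \in R^3 \text{ with } v' \equiv v \bmod \fm^{r+1}.
\end{equation}

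We now approximate $v$ by an algebraic vector which is isotropic along a curve. Choose $\gamma \in \fm^r$ squarefree and coprime to $c_1c_2c_3$, and let $A=R/\gamma$. The total ring of fractions $\Lambda$ of $A$ is a product of function fields of complex curves. Over each factor $q$ is nondegenerate, and it is isotropic by Tsen's theorem. So the punctured affine cone $\{q=0\} \setminus \{0\}$ is smooth and rational over each factor, and satisfies weak approximation.

Let $\wh\Lambda$ be the product of the completions of $\Lambda$ at the branches of $\{\gamma=0\}$ through $\Sigma$. The vector $v$ gives a point of the punctured cone over each factor of $\wh\Lambda$. The subgroups $\fm^N \wh A$ are open in $\wh\Lambda$, and $\Lambda \cap \wh A = A$. So for every $N$ there is an isotropic vector in $A^3$ congruent to $v$ modulo $\fm^N$. Lifting it and correcting the lift by a multiple of $\gamma$, we get $v' \in R^3$ and $\epsilon \in R$ with
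\[
v' \equiv v \bmod \fm^N, \qquad q(v') = \gamma\epsilon .
\]
We take $N \geq r+1$ so large that $q(v') \in \fm^N$ forces $\epsilon \in \fm^{r+1}$.

By \eqref{eq:nakayama} there is $u \in \fm R^3$ with $2q(v',u) = -\epsilon$. The vector $v''=v'+\gamma u$ satisfies
\[
q(v'') = \gamma^2 q(u), \qquad v'' \equiv v \bmod \fm^{r+1}.
\]
By \eqref{eq:nakayama} again, there is $w \in R^3$ with $q(v'',w)=\gamma$. Then
\[
q(v'',w)^2 - q(v'')q(w) = \gamma^2 a, \qquad \text{where } a = 1-q(u)q(w) \in R^\times .
\]
So $v''$ and $w$ span a plane on which $q$ becomes isotropic over $K(\sqrt a)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Artin} M. Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES 36 (1969), 23--58.

\bibitem{AM} M. Artin and D. Mumford, \emph{Some elementary examples of unirational varieties which are not rational}, Proc. London Math. Soc. 25 (1972), 75--95.

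\bibitem{Beauville} A. Beauville, \emph{Vari\'et\'es de Prym et jacobiennes interm\'ediaires}, Ann. Sci. \'Ec. Norm. Sup\'er. 10 (1977), 309--391.

\bibitem{Campana} F. Campana, \emph{The class $\mathcal C$ is not stable by small deformations}, Math. Ann. 290 (1991), 19--30.

\bibitem{CF} S. Casalaina-Martin and R. Friedman, \emph{Cubic threefolds and abelian varieties of dimension five}, J. Algebraic Geom. 14 (2005), 295--326.

\bibitem{CG} C. H. Clemens and P. A. Griffiths, \emph{The intermediate Jacobian of the cubic threefold}, Ann. of Math. 95 (1972), 281--356.

\bibitem{Collino} A. Collino, \emph{The fundamental group of the Fano surface, I}, in: Algebraic threefolds (Varenna, 1981), Lecture Notes in Math. 947, Springer, 1982.

\bibitem{dFF} T. de Fernex and D. Fusi, \emph{Rationality in families of threefolds}, Rend. Circ. Mat. Palermo 62 (2013), 127--135.

\bibitem{deJong} A. J. de Jong, \emph{The period-index problem for the Brauer group of an algebraic surface}, Duke Math. J. 123 (2004), 71--94.

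\bibitem{DS} K. DeVleming and D. Stapleton, \emph{Smooth limits of plane curves of prime degree and Markov numbers}, arXiv:2208.10595.

\bibitem{EGS} P. Engel, O. de Gaay Fortman and S. Schreieder, \emph{Matroids and the integral Hodge conjecture for abelian varieties}, arXiv:2507.15704.

\bibitem{Griffin} E. Griffin, \emph{Families of quintic surfaces and curves}, Compositio Math. 55 (1985), 33--62.

\bibitem{Hacking} P. Hacking, \emph{Compact moduli of plane curves}, Duke Math. J. 124 (2004), 213--257.

\bibitem{HP} P. Hacking and Yu. Prokhorov, \emph{Smoothable del Pezzo surfaces with quotient singularities}, Compos. Math. 146 (2010), 169--192.

\bibitem{HKT} B. Hassett, A. Kresch and Yu. Tschinkel, \emph{Stable rationality in smooth families of threefolds}, Duke Math. J. 172 (2023); arXiv:1802.06107.

\bibitem{HPT} B. Hassett, A. Pirutka and Yu. Tschinkel, \emph{Stable rationality of quadric surface bundles over surfaces}, Acta Math. 220 (2018), 341--365.

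\bibitem{Katz} S. Katz, \emph{Small resolutions of Gorenstein threefold singularities}, Contemp. Math. 116 (1991), 61--70.

\bibitem{KKPY} L. Katzarkov, M. Kontsevich, T. Pantev and T. Y. Yu, \emph{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.

\bibitem{KT} M. Kontsevich and Yu. Tschinkel, \emph{Specialization of birational types}, Invent. Math. 217 (2019), 415--432.

\bibitem{KS} B. Kreussler and J. Stevens, \emph{The versal deformation of small resolutions of conic bundles over $\bP^1\times\bP^1$ with two sections blown down}, arXiv:2409.12022.

\bibitem{LP} C. LeBrun and Y. S. Poon, \emph{Twistors, K\"ahler manifolds, and bimeromorphic geometry II}, J. Amer. Math. Soc. 5 (1992), 317--325.

\bibitem{Mumford} D. Mumford, \emph{Theta characteristics of an algebraic curve}, Ann. Sci. \'Ec. Norm. Sup\'er. 4 (1971), 181--192.

\bibitem{Sarkisov} V. G. Sarkisov, \emph{On conic bundle structures}, Math. USSR-Izv. 20 (1983), 355--390.

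\bibitem{Stacks} The Stacks Project Authors, \emph{The Stacks Project}, \url{https://stacks.math.columbia.edu}.

\end{thebibliography}

\end{document}
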